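\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[vlined,ruled,algo2e,linesnumbered]{algorithm2e}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand*{\eps}{\varepsilon}
\renewcommand*{\Pr}{\mathbb P}
\newcommand*{\E}{\mathbb E}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\opt}{\mathrm{OPT}}
\newcommand*{\val}{\mathrm{val}}
\newcommand*{\dep}{\mathrm{dep}}
\newcommand*{\1}{\mathbf{1}}

\title{Constant-Factor Adaptive Policies for Stochastic Orienteering via Conditioning on Checkpoints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Stochastic Orienteering is the common generalization of Orienteering and Stochastic Knapsack. An agent moves through a metric space and processes jobs of random duration. It earns the rewards of the jobs that it completes within a budget $B$ on travel and processing time. Since 2012, the best approximation ratio against the optimal adaptive policy has been $O(\log\log B)$. The known algorithms return non-adaptive policies, and such policies provably lose a factor of $\Omega(\sqrt{\log\log B})$.

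We give a deterministic polynomial time algorithm that computes an adaptive policy with a constant approximation ratio. For rewards that are correlated with the durations, under a joint budget or under two separate budgets, we obtain a constant ratio in quasi-polynomial time. There, too, the best previous ratios were doubly logarithmic.

We build on an idea of Rohwedder and Zenklusen for Submodular Markov Decision Processes: a policy conditions on a few past checkpoints and optimizes marginal rewards with respect to them. Our main structural result is that, for Stochastic Orienteering, the most recent checkpoint alone suffices.
\end{abstract}

\section{Introduction}
In Stochastic Orienteering, an agent starts at the root $\rho$ of an $n$-point metric space $(V,d)$ with a time budget $B$. Each vertex $v$ holds a job with reward $r_v\ge0$ and random size $S_v$. The sizes are independent and their distributions are known.\footnote{Distances, sizes, and $B$ are non-negative integers. Each distribution is given as a list of values and rational probabilities. All numbers are encoded in binary.} Moving from $u$ to $v$ takes time $d(u,v)$. Processing $v$ takes time $S_v$, cannot be aborted, and is the only way to learn $S_v$. A policy chooses the next job based on everything observed so far. The goal is to maximize the expected reward of the jobs completed by time $B$, and we denote the optimum by $\opt$.

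Gupta, Krishnaswamy, Nagarajan, and Ravi~\cite{GKNR15} introduced the problem and gave an $O(\log\log B)$-approximation. Their policy is non-adaptive, that is, it fixes the order of the jobs in advance, and they conjectured that such policies lose only a constant factor. Bansal and Nagarajan~\cite{BN15} refuted this with a lower bound of $\Omega(\sqrt{\log\log B})$, which holds even on a line. This left open whether a constant ratio can be reached by computing an adaptive policy. We show that it can.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial time algorithm for Stochastic Orienteering that computes a policy with expected reward $\Omega(\opt)$. The policy follows at most $O(\log B)$ precomputed routes, and it chooses each of them based only on its current vertex and the current time.
\end{theorem}

The budget is not violated, and the running time is polynomial in $\log B$. We are not aware of an earlier proof that a constant-factor policy of polynomial size even exists. Our constant is large, and we have not tried to reduce it.

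If the agent were paid again for repeating a job, its vertex and the time would be a sufficient state for dynamic programming. The difficulty is that each job pays only once, so the reward is a coverage function of the trajectory. This makes the problem a Submodular Markov Decision Process. For these processes, Rohwedder and Zenklusen~\cite{RZ26} recently obtained a logarithmic approximation in quasi-polynomial time. They cut the trajectory recursively into consecutive blocks, and a decision conditions only on the endpoints of a few \emph{earlier} blocks. We call such endpoints \emph{checkpoints}. After a checkpoint that was reached by a path $P$, they optimize the marginal function $f(\,\cdot\mid P)$ of the reward $f$. The inequality
\begin{equation}\label{eq:rz}
f(P')\le f(P)+f(P'\mid P)
\end{equation}
then turns the results into upper bounds, which drive a round-or-cut procedure. Used as a black box, their theorem gives only an $O(\log n)$-approximation for our problem. We keep the conditioning on past checkpoints and the marginal rewards, but we need no Sherali-Adams relaxation, and we adapt the scheme to the metric in two ways.

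First, we place checkpoints according to the \emph{regret} of the agent, which is the current time minus its distance from the root. The regret grows geometrically from one checkpoint to the next. Second, at a checkpoint at time $t$, we take marginal rewards with respect to the whole ball of radius $t$ around the root. This ball contains every history that leads to the checkpoint, so older checkpoints can be forgotten. The result is a dynamic program of polynomial size that never counts a job twice.

The main work is to show that giving up these balls costs only a constant factor, even though an optimal policy may return to the same region at many different scales. We evaluate the value function of our dynamic program along the trajectory of an optimal policy. It can only decrease there, and we charge the rewards of that policy to the decrease. An averaged version of the value function lets us also charge to delays that were likely but did not occur. This matters because an adaptive policy can profit from such luck. Finally, a dyadic decomposition of the trajectory selects blocks to be charged such that every step lies in $O(1)$ of them, rather than in one per level.

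\subsection{Correlated rewards}
In \emph{Correlated Orienteering}, the reward $r_v$ is random and may be correlated with $S_v$. Different jobs remain independent. This variant is at least as hard to approximate as Deadline TSP, and it admits a polynomial time $O(\log n\log B)$-approximation~\cite{GKNR15}. In quasi-polynomial time, Alem\'an Espinosa and Swamy~\cite{AS24} obtained the ratio $O(\log\log B)$, improving on~\cite{BN15}. They also introduced \emph{Correlated Knapsack Orienteering}, which has a budget $B_1$ for travel and a separate budget $B_2$ for processing. For it, they gave a quasi-polynomial time $O(\log\log B_2)$-approximation and showed that non-adaptive policies lose a super-constant factor. All of these algorithms return non-adaptive policies.

\begin{theorem}\label{thm:corr}
Correlated Orienteering and Correlated Knapsack Orienteering admit $O(1)$-approximate policies that can be computed in time $(nB)^{O(\log(nB))}$ times a polynomial in the input size. For the latter problem, $B=\max\{B_1,B_2\}$.
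\end{theorem}

This is quasi-polynomial in the input model of~\cite{BN15}, where distributions are tables of length $B+1$.\footnote{The running times in~\cite{AS24} are also quasi-polynomial in this model. They are smaller than ours when $B$ is much larger than $n$.} Here the policy remembers all $O(\log B)$ checkpoints, and we use~\eqref{eq:rz} directly to generate the cuts of a round-or-cut procedure.

\subsection{Other related works}
The first constant-factor approximation for Orienteering is due to Blum et al.~\cite{BCK+07}, with improvements in~\cite{BBCM04,CKP12}. Their algorithm also runs a dynamic program over vertices sorted by distance from the root. We use regret distances as in Friggstad and Swamy~\cite{FS14}, and randomly shifted dyadic intervals as in Arora~\cite{Aro98}.

When all distances are zero, non-adaptive policies do achieve constant ratios~\cite{DGV08,GKMR11}. Measuring a job by its truncated mean size goes back to~\cite{DGV08}. The use of many truncation thresholds, and the Lagrangian reduction in Lemma~\ref{lem:lagrange}, come from~\cite{GKNR15}. The algorithms in~\cite{BN15,AS24} guess portal vertices at geometrically growing processing times. These resemble our checkpoints, but they lie on one fixed path. The $O(\log\log B)$ ratio is also the one used in recent work on learning the distributions~\cite{HG26}.

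Recursion on marginal functions originates in Recursive Greedy~\cite{CP05}, and round-or-cut in~\cite{CFLP00}. For Submodular Orienteering without randomness, Rohwedder~\cite{Roh26} has since obtained a subpolynomial ratio in polynomial time.

\section{Checkpoint-Based Stochastic Orienteering}\label{sec:main}
We allow a policy to wait and to visit a vertex without processing it. Neither increases the optimum. For a function $g$ on jobs or indices, $g(A)$ is its sum over $A$, and $x^+=\max\{x,0\}$.

We often use the following consequence of independence. Suppose we sum a function of the size over some of the jobs processed by a policy. If the function and the decision to include a job are fixed before its size is revealed, then we may replace each term by its mean over that size without changing the expectation of the sum.

\subsection{Light legs}\label{sec:legs}
We start with three lemmas about the routes between two checkpoints. They are used again in Section~\ref{sec:corr}. For $s>0$, the \emph{$s$-load} of a job $v$ is
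\[
h_s(v)=\frac{\E[\min\{S_v,s\}]}{s}\in[0,1].
\]
Note that $\Pr[S_v>s]\le h_s(v)$. A \emph{leg} is a sequence of distinct jobs. It is \emph{$s$-light} if its jobs other than the last have total $s$-load at most $1/2$. An $s$-light leg $A$ thus has $h_s(A)\le3/2$. Any leg $A$ splits into at most $2h_s(A)+1$ consecutive $s$-light \emph{pieces}: scan $A$ and close the current piece as soon as its load exceeds $1/2$.

To \emph{run} a leg of unprocessed jobs at scale $s$, the agent visits its jobs in order. It processes a job if and only if the processing time spent so far in this run is less than $s$. If a processed job $v$ has size greater than $s$, the run ends after $v$ is completed, and we say that it is \emph{interrupted} at $v$. An uninterrupted run spends less than $2s$ on processing.

\begin{lemma}\label{lem:run}
Let $A$ be an $s$-light leg. Suppose a run of $A$ pays $g_v$ for each processed job $v$. In addition, it pays $U_v(S_v)$ if it is interrupted at $v$, and $U_0$ if it is not interrupted. Let
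\[
\pi_v=g_v-\E\big[(U_0-U_v(S_v))\,\1_{S_v>s}\big].
\]
Then every job of $A$ is processed with probability at least $1/2$. If $\pi_v\ge0$ for all $v\in A$, the expected payment is at least $U_0+\pi(A)/2$.
\end{lemma}
\begin{proof}
Job $v$ is processed unless the values $\min\{S_u,s\}$ of the earlier jobs $u$ sum to at least $s$. By Markov's inequality, this has probability at most $1/2$. The event is independent of $S_v$, and the run is interrupted at $v$ exactly if $v$ is processed and $S_v>s$. Hence the expected payment equals $U_0+\sum_{v\in A}\Pr[v\text{ is processed}]\cdot\pi_v$.
\end{proof}

Lightness can be enforced by Lagrangian relaxation, as in~\cite{GKNR15}.

\begin{lemma}\label{lem:lagrange}
Let $\mathcal F$ be a non-empty family of legs that is closed under taking subsequences. Let each job $v$ of each $A\in\mathcal F$ have a profit $\pi_v(A)$ that does not decrease when other jobs are deleted from $A$. Assume that membership and profits can be evaluated efficiently, and that for every $\lambda\ge0$ we have an $\alpha$-approximation for
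\[
\max_{A\in\mathcal F}\ \sum_{v\in A}\big(\pi_v(A)-\lambda h_s(v)\big)^+ .
\]
Let $\pi^*$ be the maximum of $\sum_{v\in A}\pi_v(A)^+$ over the $s$-light legs $A\in\mathcal F$. With $O(\log n)$ calls, we can find an $s$-light leg in $\mathcal F$ whose profits are non-negative and sum to at least $\pi^*/\max\{12,2\alpha\}$.
\end{lemma}
\begin{proof}
If $\pi^*=0$, the empty leg suffices. Otherwise, $\pi^*$ is within a factor $n$ of the best profit of a one-job leg. By trying $O(\log n)$ values, we may therefore assume $\pi^*/6<\lambda\le\pi^*/3$. The displayed maximum is then at least $\pi^*-3\lambda/2\ge\pi^*/2$.

Take an $\alpha$-approximate solution and delete the jobs that contribute zero. The remaining leg $A$ has profit at least $\pi^*/(2\alpha)$, and $\pi_v(A)\ge\lambda h_s(v)$ for all $v\in A$. If $A$ is light, we return it. Otherwise, we return its first piece, which has profit at least $\lambda/2>\pi^*/12$.
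\end{proof}

The third lemma says that, during a period of processing time $s$, one light leg captures a constant fraction of what an adaptive policy earns. The leg is chosen in hindsight.

\begin{lemma}\label{lem:piece}
Consider a deterministic policy in which some of the processed jobs are marked and given a non-negative weight. Both are determined before the size of the job is revealed. Suppose that the marked jobs other than the last one always have total size at most $s$. Split the sequence of marked jobs into $s$-light pieces as above. Then
\[
\E[\text{total weight}]\le 6\cdot\E[\text{largest weight of a piece}],
\]
where the largest weight is zero if no job is marked.
\end{lemma}
\begin{proof}
For $y\ge0$, let $Z_y$ be the number of pieces of weight greater than $y$. We have $Z_y\ge1$ exactly if, at some marked job, the weight of the current piece exceeds $y$. Condition on the history up to the completion of the first such job. The values $\min\{S_v,s\}/s$ of the later marked jobs always sum to at most $2$, so their expected total load is at most $2$. Hence at most $5$ further pieces are started in expectation, and $\E[Z_y]\le6\,\Pr[Z_y\ge1]$. Integrating over $y$ gives the claim.
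\end{proof}

\subsection{Dynamic programming over checkpoints}\label{sec:dp}
We first normalize the instance. We multiply all distances and sizes by $7$, attach a new root without a job at distance $1$ from the old root, and replace the budget $B$ by $7B+7$. A completion time $t$ becomes $7t+1$. By integrality, the same jobs are completed in time as before, even if the agent first waits for $6$ time units. From now on, $\rho$ and $B$ refer to the new instance. Define
\[
a(v)=d(\rho,v),\qquad \sigma(v)=B-a(v),\qquad \delta(u,v)=a(u)+d(u,v)-a(v).
\]
We discard jobs with $\sigma(v)<0$. Every job has $a(v)\ge1$. The function $\delta$ satisfies the triangle inequality, $0\le\delta(u,v)\le2d(u,v)$, and $\delta(\rho,v)=0$.

The agent is in \emph{state} $(u,L)$ if it is at $u$ at time $a(u)+L$. We call $L$ its \emph{regret}. Moving from $u$ to $v$ increases the regret by $\delta(u,v)$, and processing $v$ increases it by $S_v$. Job $v$ pays if the regret at its completion is at most $\sigma(v)$. We call $v$ \emph{safe} if $\Pr[S_v\le\sigma(v)/2]\ge1/2$.

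\paragraph*{Types.}
In the rest of this section, a \emph{scale} is a power of two in $[1,B]$. A \emph{type} is a tuple $\theta=(m,z,w,s)$, where $m\in\{a(v):v\in V\}$, $s$ is a scale, and $z,w\in V$ satisfy $\delta(z,w)\le s$. A leg \emph{fits} $\theta$ if
\begin{itemize}[nosep]
\item each of its jobs $v$ is safe and satisfies $m\le a(v)\le B-6s$, and
\item the walk from $z$ through the leg to $w$ has $\delta$-length at most $s$.
\end{itemize}
Type $\theta$ is \emph{available} in state $(u,L)$ if
\[
a(u)+L<m\qquad\text{and}\qquad L+\delta(u,z)\le s .
\]
The first condition says that the leg avoids the ball of all jobs that the agent could have reached so far.

We will compute a leg $A_\theta$ and a value $G_\theta$ for every type. For real $L\ge0$, we set
\[
F(u,L)=\max\big(\{0\}\cup\{G_\theta:\theta\text{ is available in }(u,L)\}\big),\qquad F_0=F(\rho,0).
\]
If $L'\ge L+\delta(u,u')$, then every type available in $(u',L')$ is also available in $(u,L)$. Thus,
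\begin{equation}\label{eq:mono}
F(u,L)\ge F(u',L')\qquad\text{whenever } L'\ge L+\delta(u,u').
\end{equation}
In particular, $F\le F_0$ everywhere. Moreover, $F(u,L)$ depends only on types of scale at least $L$. Algorithm~\ref{alg:dp} is therefore well defined.

\begin{algorithm2e}
\DontPrintSemicolon
\caption{Dynamic program over checkpoints}\label{alg:dp}
\For{each type $\theta=(m,z,w,s)$, in order of decreasing scale $s$}{
For every job $v$, let $\pi_v=r_v-\E\big[(F(w,4s)-F(v,4S_v))\,\1_{S_v>s}\big]$.\;
Apply Lemma~\ref{lem:lagrange} to the legs that fit $\theta$, with profits $\pi_v$, to get $A_\theta$.\;
Let $G_\theta=F(w,4s)+\pi(A_\theta)/2$.\;
}
\end{algorithm2e}

A $z$-$w$ walk has $\delta$-length at most $s$ exactly if its length is at most $a(w)-a(z)+s$. The subproblem in Lemma~\ref{lem:lagrange} is thus \emph{point-to-point Orienteering}: given non-negative vertex weights, find a $z$-$w$ walk within a length bound that visits vertices of maximum total weight. This problem has a deterministic $3$-approximation~\cite{BBCM04}. After the usual rounding of the weights, it runs in polynomial time with ratio $\alpha=4$. Lemma~\ref{lem:lagrange} then loses a factor of $12$.

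There are $O(n^3\log B)$ types. Let $\Gamma$ be a common denominator of the input numbers. The values at the $j$th largest scale are multiples of $(2\Gamma)^{-j}$, and the next proof shows that $F_0\le r(V)$. Hence Algorithm~\ref{alg:dp} runs in polynomial time.

\paragraph*{The policy.}
The agent starts in state $(\rho,0)$. In state $(u,L)$, it stops if $F(u,L)=0$. Otherwise, it picks an available type $\theta=(m,z,w,s)$ with $G_\theta=F(u,L)$, moves to $z$, and runs $A_\theta$ at scale $s$. If the run is interrupted at $v$, it waits until its state is $(v,4S_v)$. If not, it moves to $w$ and waits until its state is $(w,4s)$. It then repeats these steps from the new state, which is the next checkpoint.

\begin{lemma}\label{lem:policy}
The policy is well defined, runs $O(\log B)$ legs, and has expected reward at least $F_0/2$.
\end{lemma}
\begin{proof}
Every job processed before state $(u,L)$ has $a(v)\le a(u)+L<m$. So the jobs of $A_\theta$ are unprocessed, and their sizes are independent of the history. The agent reaches $z$ with regret at most $s$, and the travel from $z$ to $w$ adds at most $s$. Each processed job $v$ is thus started with regret less than $3s\le\sigma(v)/2$. After an interruption at $v$, the regret is less than $3s+S_v<4S_v$. Without an interruption, the agent reaches $w$ with regret less than $4s$. This shows that the next checkpoint can be reached. It also shows that the scale grows by a factor of at least $4$ from one leg to the next.

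We claim that the jobs processed after checkpoint $(u,L)$ have expected total $r$-value at least $F(u,L)$. This follows by induction on the number of scales that are at least $L$. The induction step is Lemma~\ref{lem:run} with $g_v=r_v$, $U_0=F(w,4s)$, and $U_v(k)=F(v,4k)$. Finally, every processed job is safe and is started with regret at most $\sigma(v)/2$. It is therefore completed in time with probability at least $1/2$.
\end{proof}

\paragraph*{Main statement.}
Let $M=\max_v r_v\cdot\Pr[S_v\le\sigma(v)]$ be the value of the best policy that processes a single job.

\begin{lemma}\label{lem:main}
$\opt\le10^6\,F_0+6M$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Lemma~\ref{lem:main}]
Run Algorithm~\ref{alg:dp}. If $F_0/2\ge M$, return the policy of Lemma~\ref{lem:policy}. Otherwise, return the best single job. The expected reward is at least $\max\{F_0/2,M\}=\Omega(\opt)$.
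\end{proof}

It remains to prove Lemma~\ref{lem:main}. Besides~\eqref{eq:mono}, the proof rests on the following inequality. It bounds the reward of a light leg by decreases of $F$.

\begin{lemma}\label{lem:bellman}
Let $(u,L)$ be a state, $s$ a scale, and $A=(z_1,\dots,z_k)$ a non-empty $s$-light leg of safe jobs. Suppose that $a(u)+L<a(z_j)\le B-6s$ for all $j$, and that the walk $u,z_1,\dots,z_k$ has $\delta$-length at most $s-L$. Then
\[
r(A)\le24\big(F(u,L)-F(z_k,4s)\big)+\sum_{v\in A}\E\big[(F(u,L)-F(v,4S_v))\,\1_{S_v>s}\big].
\]
\end{lemma}
\begin{proof}
The type $\theta=(\min_j a(z_j),z_1,z_k,s)$ is available in $(u,L)$, and $A$ fits it. Hence
\[
F(u,L)\ge G_\theta\ge F(z_k,4s)+\frac1{24}\sum_{v\in A}\pi_v^+ .
\]
In particular, $F(z_k,4s)\le F(u,L)$. It follows that $r_v\le\pi_v^++\E[(F(u,L)-F(v,4S_v))\1_{S_v>s}]$. Summing over $v\in A$ gives the claim.
\end{proof}

\subsection{Unsafe and late jobs}\label{sec:late}
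Fix a deterministic optimal policy that first waits for $6$ time units and never starts a job after time $B$. Let $v_1,\dots,v_N$ be the random sequence of jobs it processes, and let $S_i$ and $t_i$ be the size and starting time of $v_i$. We identify a processed job with its index. With $v_0=\rho$ and $t_0=0$, define
\[
R_i=t_i-a(v_i),\qquad \tau_i=t_i+R_i=a(v_i)+2R_i .
\]
For $i\ge1$, we have $6\le R_i\le\sigma(v_i)$, and we let $s_i$ be the power of two with $4R_i\le s_i<8R_i$. All of these numbers are known before $S_i$ is revealed. Setting $S_0=0$, we have
\begin{equation}\label{eq:regret}
R_{i+1}\ge R_i+S_i+\delta(v_i,v_{i+1}).
\end{equation}
Thus $R_i$, $\tau_i$, and $s_i$ are non-decreasing. We call job $i$ \emph{early} if $\tau_i+7s_i\le B$, and \emph{late} otherwise. The late jobs form a suffix of the sequence.

\begin{lemma}\label{lem:unsafe}
The expected reward from jobs that are not safe is at most $6M$.
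\end{lemma}
\begin{proof}
Call job $i$ \emph{long} if $S_i>\sigma(v_i)/2$, and let $i$ be the first long job. It ends after time $B-\sigma(v_i)/2$. Every later job $j$ has $\sigma(v_j)\ge R_j>\sigma(v_i)/2$, so every later long job takes more than $\sigma(v_i)/4$ time. Hence there are at most three long jobs. A job that is not safe is long with probability more than $1/2$. So at most $6$ such jobs are started in expectation, and each of them has expected reward at most $M$.
\end{proof}

Once a job is late, the remaining time is at most a constant times the regret. An agent that travels directly from the root has this regret to spare, so the rest of the trajectory is covered by a few legs that start at the root.

\begin{lemma}\label{lem:late}
The expected total $r$-value of the late safe jobs is at most $10^5F_0$.
\end{lemma}
\begin{proof}
Condition on the history up to the start of the first late job $k$. Let $s$ be the scale with $R_k/12<s\le R_k/6$. Then $B-t_k<R_k+7s_k<57R_k<684s$. Every late job $i$ has $\sigma(v_i)\ge R_k\ge6s$.

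The late jobs other than the last have total size at most $684s$, so the expected $s$-load of all late jobs is at most $685$. The walk $v_k,\dots,v_N$ has $\delta$-length at most $1368s$. It can thus be cut into at most $1369$ segments of $\delta$-length at most $s$ each. We split the safe jobs of each segment into $s$-light pieces. This gives at most $1369+2\cdot685=2739$ pieces in expectation. Lemma~\ref{lem:bellman} applies to each piece in state $(\rho,0)$ and bounds its $r$-value by $24F_0+\frac32F_0$.
\end{proof}

\subsection{Charging rewards to the value function}\label{sec:charge}
We now turn to the early safe jobs. We follow $F$ along the optimal trajectory with the regret doubled, and set
\[
\Phi_i=F(v_i,2R_i).
\]
The state $(v_i,2R_i)$ has time $\tau_i$. By~\eqref{eq:mono} and~\eqref{eq:regret}, $F_0=\Phi_0\ge\Phi_1\ge\dots\ge\Phi_N\ge0$.

Lemma~\ref{lem:bellman} bounds the reward of a leg by the decrease of $F$ that comes from raising the regret to $4s$. The optimal trajectory need not experience this decrease. It may process jobs of large total $s$-load whose sizes all turn out to be small. We would like to charge to the \emph{expected} decrease instead. This fails for $F$ itself, because a delay much smaller than $s$ may leave $F$ unchanged. We therefore average over the scaling of the regret and define, for $R>0$,
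\[
\Psi(u,R)=\int_0^1F(u,R/\kappa)\,\mathrm d\kappa .
\]
Under $\Psi$, a small delay costs a proportional share of what a large delay costs under $F$.

\begin{lemma}\label{lem:average}
For all $u\in V$, $R,x>0$, and $S\ge0$,
\[
\Psi(u,R)-\Psi(u,R+S)\ge\min\Big\{\frac Sx,\frac12\Big\}\cdot\big(F(u,2R)-F(u,x)\big)^+ .
\]
\end{lemma}
\begin{proof}
The function $F(u,\cdot)$ is non-negative, non-increasing, and zero beyond $B$. For $y\ge0$, let $\xi_y=\sup(\{0\}\cup\{L:F(u,L)>y\})$. Then $\Psi(u,R)=\int_0^\infty(1-R/\xi_y)^+\,\mathrm dy$, where the integrand is zero if $\xi_y=0$. The integrand is non-increasing in $R$. For $F(u,x)\le y<F(u,2R)$, we have $2R\le\xi_y\le x$, and hence
\[
\Big(1-\frac R{\xi_y}\Big)^+-\Big(1-\frac{R+S}{\xi_y}\Big)^+=\min\Big\{\frac S{\xi_y},\,1-\frac R{\xi_y}\Big\}\ge\min\Big\{\frac Sx,\frac12\Big\}.\qedhere
\]
\end{proof}

For job $i$, let $\E_S$ denote the expectation over a fresh copy $S$ of the size of $v_i$, with the trajectory held fixed. Define
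\[
\ell_i=\Psi(v_i,R_i)-\E_S[\Psi(v_i,R_i+S)]\ge0 .
\]
Lemma~\ref{lem:average} with $x=12s$, and with $x=4S$, gives for every scale $s$ that
\begin{align}
h_s(v_i)\cdot\big(\Phi_i-F(v_i,12s)\big)^+&\le12\,\ell_i,\label{eq:small}\\
\E_S\big[(\Phi_i-F(v_i,4S))\,\1_{S>s}\big]&\le4\,\ell_i.\label{eq:large}
\end{align}
We add a dummy index $N+1$ with $\Phi_{N+1}=\ell_{N+1}=0$ and $R_{N+1}=\infty$. The \emph{charge} of index $i\in\{1,\dots,N+1\}$ is
\[
\phi_i=\Phi_{i-1}-\Phi_i+\ell_i\ge0 .
\]
By~\eqref{eq:mono} and~\eqref{eq:regret}, we have $\Psi(v_i,R_i+S_i)\ge\Psi(v_{i+1},R_{i+1})$ for $1\le i<N$. So the differences $\Psi(v_i,R_i)-\Psi(v_i,R_i+S_i)$ always sum to at most $F_0$. Their conditional means are the numbers $\ell_i$. It follows that
\begin{equation}\label{eq:total}
\E\Big[\sum_{i=1}^{N+1}\phi_i\Big]\le2F_0 .
\end{equation}
The next lemma holds for every outcome. It describes when the charges of an interval of indices pay for a set of jobs.

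\begin{lemma}\label{lem:pay}
Let $s$ be a scale and $I=\{p,\dots,q\}\subseteq\{1,\dots,N+1\}$. Let $A\subseteq I$ be a set of safe jobs with $\tau_{p-1}<a(v_i)\le B-6s$ and $s_i\le s$ for all $i\in A$. Suppose that one of the following holds:
\begin{enumerate}[nosep,label=(\roman*)]
\item $R_q\ge4s$, or
\item there is a set of jobs $Q\subseteq I$ with $h_s(Q)\ge1$ and $\tau_j\ge\tau_i-s$ for all $j\in Q$ and $i\in A$.
\end{enumerate}
Then $r(A)\le292\,(2h_s(A)+1)\,\phi(I)$.
\end{lemma}
\begin{proof}
After splitting $A$ into pieces, it suffices to show $r(A)\le292\,\phi(I)$ for a non-empty $s$-light set $A$. Let $e$ be its last index. By~\eqref{eq:regret}, the walk from $v_{p-1}$ through $A$ has $\delta$-length at most $R_e-R_{p-1}\le s-2R_{p-1}$. Lemma~\ref{lem:bellman} in state $(v_{p-1},2R_{p-1})$ yields
\begin{equation}\label{eq:pay}
r(A)\le24\big(\Phi_{p-1}-F(v_e,4s)\big)+\sum_{i\in A}\E_S\big[(\Phi_{p-1}-F(v_i,4S))\,\1_{S>s}\big].
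\end{equation}
We bound both terms by multiples of $\phi(I)=\Phi_{p-1}-\Phi_q+\ell(I)$.

\paragraph*{The sum.}
By~\eqref{eq:large} and $\Phi_i\ge\Phi_q$, the term for $i$ is at most $h_s(v_i)(\Phi_{p-1}-\Phi_q)+4\ell_i$. As $h_s(A)\le3/2$, the sum is at most $4\phi(I)$.

\paragraph*{The first term.}
We show that $\Phi_q-F(v_e,4s)\le12\,\ell(I)$. Then the first term of~\eqref{eq:pay} is at most $288\,\phi(I)$, and the lemma follows.

In case (i), the claim is trivial if $q=N+1$. Otherwise, $4s+\delta(v_e,v_q)\le2R_q$, and~\eqref{eq:mono} gives $F(v_e,4s)\ge\Phi_q$.

In case (ii), let $j\in Q$. If $j\ge e$, then $\delta(v_e,v_j)\le R_j$. If $j<e$, then the symmetry of $d$ gives $\delta(v_e,v_j)\le2d(v_j,v_e)\le2(\tau_e-\tau_j)\le2s$. In both cases,~\eqref{eq:mono} implies
\[
F(v_e,4s)\ge F(v_j,R_j+6s)\ge\min\{\Phi_j,F(v_j,12s)\},
\]
where we used $R_j+6s\le\max\{2R_j,12s\}$. Together with $\Phi_q\le\Phi_j$ and~\eqref{eq:small}, this yields $h_s(v_j)\,(\Phi_q-F(v_e,4s))^+\le12\ell_j$. Summing over $j\in Q$ proves the claim, because $h_s(Q)\ge1$.
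\end{proof}

\subsection{Covering the trajectory by dyadic blocks}\label{sec:cover}
We now cover a constant fraction of the early reward by applications of Lemma~\ref{lem:pay} whose intervals have bounded overlap. Because of the condition $\tau_{p-1}<a(v_i)$, we think of job $i$ as occupying the whole range $[a(v_i),\tau_i]$, which has length $2R_i$.

\paragraph*{Cells.}
Let $\Lambda\ge B$ be a power of two, and choose $\omega\in\{0,\dots,\Lambda-1\}$ uniformly and independently of the sizes. A \emph{cell} is an interval $J=[\omega+ks,\omega+(k+1)s)$, with $k\in\Z$ and $|J|=s$ a scale, whose right endpoint is at most $B-6s$. Any two cells are nested or disjoint.

For an early job $i$, the grid interval of length $s_i$ that contains $\tau_i$ is a cell. We call it the \emph{home} of $i$. Job $i$ is \emph{good} if it is early and safe and its home also contains $a(v_i)$. For a fixed trajectory, an early safe job is good with probability $1-2R_i/s_i\ge1/2$. We set $\bar r_i=r_{v_i}$ if $i$ is good, and $\bar r_i=0$ otherwise.

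The \emph{block} of a cell $J$ is
\[
I_J=\{i\in\{1,\dots,N\}:\tau_i\in J,\ s_i\le|J|\}.
\]
It is an interval of indices. Nested cells have nested blocks, and disjoint cells have disjoint blocks that appear in the same order as the cells. If $p$ is the first index of $I_J$, then
\begin{equation}\label{eq:fresh}
\tau_{p-1}<a(v_i)\le B-6|J|\qquad\text{for all good }i\in I_J .
\end{equation}
Indeed, the home of $i$ lies in $J$, so $a(v_i)\in J$. If $p=1$, then $\tau_{p-1}=0<a(v_i)$. If $p>1$, then $s_{p-1}\le|J|$ and $p-1\notin I_J$, so $\tau_{p-1}$ lies to the left of $J$.

\paragraph*{Thinning.}
A cell $J$ is \emph{heavy} if $h_{|J|}(I_J)\ge1$. The block of a heavy cell satisfies condition (ii) of Lemma~\ref{lem:pay}, but its load may be too large for the lemma to be useful. We therefore drop some jobs.

Job $i\in I_J$ \emph{overflows} $J$ if the jobs of $I_J$ before $i$ have total $|J|$-load at least $1$. Let $T_J$ be the set of jobs for which $J$ is the largest cell that they overflow. These sets are disjoint. Split $T_J$ into $|J|$-light pieces, and let $X_J$ be a piece of largest $\bar r$-value, or the empty set if $T_J=\emptyset$. Let $X$ consist of all sets $X_J$ and of the jobs that overflow no cell.

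For fixed $\omega$, both $\bar r_i$ and the membership of $i$ in $T_J$ are known before $S_i$ is revealed. Since $\tau_{i+1}-\tau_i\ge S_i$, the jobs of $T_J$ other than the last have total size at most $|J|$. Lemma~\ref{lem:piece} thus gives $\E[\bar r(T_J)]\le6\,\E[\bar r(X_J)]$. Summing over the cells and averaging over $\omega$, we obtain
\begin{equation}\label{eq:thin}
\E\Big[\sum_{i\text{ early and safe}}r_{v_i}\Big]\le2\,\E\Big[\sum_{i=1}^N\bar r_i\Big]\le12\,\E[\bar r(X)].
\end{equation}

\begin{lemma}\label{lem:cover}
For every outcome, $\bar r(X)\le128\cdot292\cdot\sum_{i=1}^{N+1}\phi_i$.
\end{lemma}
\begin{proof}
We treat the blocks of heavy cells first and the remaining jobs second.

\paragraph*{Heavy cells.}
Let $J$ be an inclusion-wise maximal heavy cell. Only heavy cells can be overflowed. So a job that overflows $J$ overflows no larger cell and belongs to $T_J$. If such a job lies in $X$, it lies in $X_J$. The jobs of $I_J$ that do not overflow $J$ have load less than $2$. Hence $h_{|J|}(X\cap I_J)\le7/2$.

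By~\eqref{eq:fresh}, Lemma~\ref{lem:pay}(ii) applies to the good jobs of $X\cap I_J$, with $s=|J|$ and $I=Q=I_J$. It gives $\bar r(X\cap I_J)\le8\cdot292\,\phi(I_J)$. The blocks of the maximal heavy cells are disjoint and contain the blocks of all heavy cells. Together, they contribute at most $8\cdot292\sum_i\phi_i$.

\paragraph*{The remaining jobs.}
Let $Y$ be the set of good jobs that lie in the block of no heavy cell. Let $\mathcal K$ consist of the inclusion-wise maximal cells among the homes of jobs in $Y$. These cells are disjoint and not heavy, and their blocks cover $Y$. Moreover, the block of each $K\in\mathcal K$ contains a job $i$ with $s_i=|K|$.

Fix a scale $s$ for which $\mathcal K_s=\{K\in\mathcal K:|K|=s\}$ is non-empty. Let $p_s$ be the first index in the block of the leftmost cell of $\mathcal K_s$, and let $q_s\le N+1$ be the first index with $R_{q_s}\ge4s$. All blocks of $\mathcal K_s$ lie in $I^s=\{p_s,\dots,q_s\}$, because their jobs have regret at most $s/4$.

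Group these blocks from left to right into \emph{batches}, and close a batch as soon as its $s$-load is at least $1$. Every batch has load less than $2$, and all batches except possibly the last have load at least $1$. We apply Lemma~\ref{lem:pay} to the good jobs of each batch, with an interval that starts at the first index of the batch. This is allowed by~\eqref{eq:fresh} and the monotonicity of $\tau$. For the last two batches, the interval ends at $q_s$, and we use condition (i). For any other batch, the interval ends with the next batch, and we use condition (ii) with $Q$ equal to that next batch. All these intervals lie in $I^s$, and each index belongs to at most four of them. So the blocks of $\mathcal K_s$ have total $\bar r$-value at most $4\cdot5\cdot292\,\phi(I^s)$.

\paragraph*{Overlap between scales.}
We claim that every index $j$ lies in at most six of the intervals $I^s$. Suppose $j\in I^s$. Then $R_{j-1}<4s$. Let $K$ be the leftmost cell of $\mathcal K_s$. Since the blocks of $\mathcal K$ are disjoint, $j\in I_K$ holds for at most one scale $s$. Otherwise, $j$ comes after all jobs of $I_K$, including one with $s_i=s$. Then $R_{j-1}\ge R_i>s/8$. At most five powers of two satisfy $R_{j-1}/4<s<8R_{j-1}$, which proves the claim.

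Hence $\bar r(Y)\le120\cdot292\sum_i\phi_i$. Adding the bound for the heavy cells completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
By~\eqref{eq:thin}, Lemma~\ref{lem:cover}, and~\eqref{eq:total}, the early safe jobs contribute at most $12\cdot128\cdot292\cdot2F_0\le9\cdot10^5F_0$. By Lemmas~\ref{lem:unsafe} and~\ref{lem:late}, all other jobs contribute at most $10^5F_0+6M$.
\end{proof}

\section{Correlated Orienteering}\label{sec:corr}
With correlated rewards, a job may lose its value long before time $B$, even if it is close to the root. The analysis of Section~\ref{sec:main} then no longer applies. We instead take marginal rewards with respect to the legs that were actually planned, and we place checkpoints according to processing time.

We treat both problems of Theorem~\ref{thm:corr} in one model. The agent earns $g_v(t,W)$ when it starts job $v$ after total travel time $t$ and total processing time $W$. For the two problems, we set
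\[
g_v(t,W)=\E\big[r_v\,\1_{t+\lfloor W\rfloor+S_v\le B}\big]
\qquad\text{and}\qquad
g_v(t,W)=\1_{t\le B_1}\cdot\E\big[r_v\,\1_{\lfloor W\rfloor+S_v\le B_2}\big],
\]
respectively. Since different jobs are independent, this preserves the expected reward of every policy, and an optimal policy does not need to observe rewards. The function $g_v$ is non-increasing in both arguments and is zero if $t>B$ or $W\ge B+1$. We may therefore cap all sizes and distances at $B+1$. We do not apply the normalization of Section~\ref{sec:dp}. In this section, $M=\max_vg_v(d(\rho,v),0)\le\opt$, and we assume $M>0$.

We use the following result of Friggstad and Swamy.

\begin{theorem}[\cite{FS21}]\label{thm:fs}
Consider an $n$-point metric with integer distances at most $\Delta$ and a root. Suppose each vertex has a non-negative reward that is a non-increasing function of its visiting time, given by a value oracle. There is an $\alpha$-approximation with $\alpha=O(1)$ for finding a rooted path of maximum reward, which runs in time $n^{O(\log(n\Delta))}$.
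\end{theorem}

\paragraph*{Creating slack.}
We compare against an \emph{inflated} problem. Its states are triples $x=(u,t,W)$ of a vertex, a travel time, and a processing time, and they evolve as usual. However, starting $v$ in state $(v,t,W)$ earns only $g_v(t,8W)$. Let $\val(x\mid D)$ be its optimal value from state $x$ when the jobs in $D$ may not be used. Let $x_0=(\rho,0,1/16)$.

\begin{lemma}\label{lem:inflate}
$\val(x_0\mid\emptyset)\ge\opt/32$.
\end{lemma}
\begin{proof}
Follow the route of an optimal policy, but process each of its jobs only with probability $1/16$. For a skipped job, draw a size from its distribution and report it to the policy. The real and drawn sizes are independent of the coin flips, and we condition on them.

Consider a job $v$ that the optimal policy starts after travel time $t$ and processing time $W$. Our processing time $W'$ at this point has mean $W/16$, so $8W'\le W$ with probability at least $1/2$. Independently, we process $v$ with probability $1/16$. If both events occur, we earn $g_v(t,1/2+8W')=g_v(t,8W')\ge g_v(t,W)$.
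\end{proof}

The values are monotone: for $t'\ge t+d(u,u')$, $W'\ge W$, and $D'\supseteq D$,
\begin{equation}\label{eq:valmono}
\val((u,t,W)\mid D)\ge\val((u',t',W')\mid D').
\end{equation}
They also satisfy the following form of~\eqref{eq:rz}. For $x=(u,t,W)$ and every set $A$ of jobs,
\begin{equation}\label{eq:cut}
\val(x\mid D)\le\sum_{v\in A}g_v(t,8W)+\val(x\mid D\cup A).
\end{equation}
Indeed, a policy can skip the jobs of $A$ and draw their sizes instead. It then loses at most $g_v(t,8W)$ for each $v\in A$, and it starts no other job later than before.

\paragraph*{Checkpoints.}
A \emph{checkpoint} is a state $x=(u,t,W)$, where $t$ is an integer with $d(\rho,u)\le t\le B$ and $W\le B+1$ is a positive multiple of $1/16$. There are $O(nB^2)$ checkpoints, and each has $\val(x\mid D)\le nM$. Let $\dep(x)$ be the least integer $j\ge0$ with $8\cdot4^jW\ge B+1$. If $\dep(x)=0$, then $\val(x\mid D)=0$. An agent in the original problem is \emph{at} $(x,D)$ if it is at vertex $u$, has traveled for at most $t$, has processed for at most $4W$, and has only processed jobs in $D$.

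Let $\dep(x)\ge1$ and $s=4W$. A \emph{target} is a pair $(w,t')$ of a vertex and an integer with $t+d(u,w)\le t'\le B$. A leg $A$ \emph{fits} the target if it avoids $D$ and the walk from $u$ through $A$ to $w$ has length at most $t'-t$. For $v\in A$, let $t_v$ be $t$ plus the length of this walk up to $v$. We write $g(A)=\sum_{v\in A}g_v(t_v,8W)$. The \emph{successors} of $A$ are the following pairs $(y,D_y)$:
\begin{itemize}[nosep]
\item the checkpoint $y_0=(w,t',4W)$, with the set $D\cup A$;
\item for each $v\in A$ and each possible size $k>s$ of $v$, the checkpoint $(v,t_v,k)$, with the union of $D$ and the jobs of $A$ up to and including $v$.
\end{itemize}
Every successor has $\dep(y)<\dep(x)$.

Suppose an agent at $(x,D)$ runs $A$ at scale $s$. It starts every processed job $v$ with processing time less than $8W$, and so it earns at least $g_v(t_v,8W)$. After an interruption at $v$ with size $k$, its processing time is less than $8W+k<4k$. Without an interruption, it moves on to $w$ with processing time less than $12W$. In either case, the agent is at the corresponding successor.

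\paragraph*{Round-or-cut.}
To choose a leg, we need the values of its successors. These values in turn depend on the jobs that the leg uses up. We resolve this circularity as in~\cite{RZ26}. We optimize against optimistic estimates $U$, and we use~\eqref{eq:cut} to lower an estimate whenever the recursion fails to meet it. The details are in Algorithm~\ref{alg:roc}, where
\[
\beta=\max\{12,\lceil2\alpha\rceil\},\qquad C=48\beta,\qquad \eps=\frac{M}{64\,C\,\dep(x_0)}.
\]

\begin{algorithm2e}
\DontPrintSemicolon
\SetKwFor{Loop}{loop}{}{end}
\caption{Round-or-cut over checkpoints}\label{alg:roc}
\KwIn{Checkpoint $x=(u,t,W)$ and set of jobs $D$.}
\KwOut{A policy and a number $H$.}
\lIf{$\dep(x)=0$}{\Return the empty policy and $H=0$}
Let $s=4W$, and let $U(y)=nM$ for all checkpoints $y$.\;
\For{each target $(w,t')$, with $y_0=(w,t',4W)$}{
\Loop{}{
For $v\notin D$, let $\pi_v(t_v)=\frac12g_v(t_v,8W)-\E\big[(U(y_0)-U(v,t_v,S_v))\,\1_{S_v>s}\big]$.\;
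Apply Lemma~\ref{lem:lagrange} to the legs that fit the target, with these profits, to get $A$.\;
Recurse on each successor $(y,D_y)$ of $A$ to get a policy and a number $H_y$.\;
\uIf{$H_y+g(A)/C<U(y)-\eps$ for some successor $y$}{
\emph{Cut:} let $b=U(y)-\eps$. Set $U(y')=\min\{U(y'),b\}$ for $y'=y$ and for all $y'$ that differ from $y$ only by a larger travel time.\;
}
\Else{
\emph{Round:} record the policy that runs $A$ and then continues with the policy of the successor reached. Record the number $U(y_0)+\pi(A)/2$ with it, and leave the loop.\;
}
}
}
\Return the recorded pair with the largest number.
\end{algorithm2e}

The cuts keep $U$ non-increasing in the travel time. Hence $\pi_v$ is non-increasing in $t_v$, and deleting jobs from a leg does not lower the profits of the others. The subproblem in Lemma~\ref{lem:lagrange} is solved by Theorem~\ref{thm:fs} with root $u$. Job $v\notin D$ gets the reward $(\pi_v(t_v)-\lambda h_s(v))^+$ if $t_v+d(v,w)\le t'$, and all other rewards are zero. Deleting the jobs of reward zero from the returned path gives a leg that fits the target.

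\begin{lemma}\label{lem:roc}
Algorithm~\ref{alg:roc} makes $(nB)^{O(1)}$ direct recursive calls, and its output satisfies the following.
\begin{enumerate}[nosep,label=(\roman*)]
\item An agent at $(x,D)$ that follows the policy earns at least $H-\eps\cdot\dep(x)$ in expectation.
\item $H\ge\val(x\mid D)/C$.
\end{enumerate}
\end{lemma}
\begin{proof}
We argue by induction on $\dep(x)$. The case $\dep(x)=0$ is clear.

\paragraph*{Validity of the cuts.}
We show that, throughout the call,
\begin{equation}\label{eq:inv}
U(y)\ge\val(y\mid D)/C\qquad\text{for all checkpoints }y .
\end{equation}
This holds initially. Let $(y,D_y)$ be a successor of $A$. Its travel time is at least $t_v$ for all $v\in D_y\setminus D$, and its processing time is at least $W$. By~\eqref{eq:cut} and induction, $\val(y\mid D)\le g(A)+CH_y$. So a cut preserves~\eqref{eq:inv} at $y$, and by~\eqref{eq:valmono} also at the other modified checkpoints.

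In particular, $U$ stays non-negative. Each cut lowers an entry by $\eps$, so there are at most $O(nB^2)\cdot nM/\eps=(nB)^{O(1)}$ cuts. There are $O(nB)$ targets, and each leg has $O(nB)$ successors. This proves the bound on the number of calls.

\paragraph*{Value of the policy.}
Consider the moment at which a pair is recorded. By induction, the policy of each successor $y$ earns at least
\[
H_y-\eps(\dep(x)-1)\ge U(y)-g(A)/C-\eps\cdot\dep(x).
\]
We split the reward $g_v(t_v,8W)$ of each job of $A$ into two halves. By Lemma~\ref{lem:run}, the first halves and the $U$-value of the successor reached have expected sum at least $U(y_0)+\pi(A)/2$. Each job is processed with probability at least $1/2$, so the second halves contribute at least $g(A)/4\ge g(A)/C$. This proves (i).

\paragraph*{Comparison with the optimum.}
All recorded numbers are non-negative, so we may assume $\val(x\mid D)>0$. Fix a deterministic optimal policy for the inflated problem from $x$ without the jobs in $D$. We may assume that it starts no job after travel time $B$. Mark the jobs that it starts while its processing time is less than $4W$. They form a prefix $v_1,\dots,v_N$ with $N\ge1$, and those before the last have total size less than $s$.

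Let $t_i$ be the travel time at $v_i$, and let $\gamma_i\le g_{v_i}(t_i,8W)$ be the amount earned there. Let $O_0=\val(x\mid D)$, and let $O_i$ be the optimal remaining value after $v_i$ is completed. We write $O_i(k)$ for the value that $O_i$ takes, given the earlier history, if $v_i$ has size $k$. By~\eqref{eq:valmono} and optimality,
\begin{equation}\label{eq:O}
O_i(k)\le O_{i-1}\qquad\text{and}\qquad \E_S[O_{i-1}-O_i(S)]=\gamma_i,
\end{equation}
where $S$ is a fresh copy of the size of $v_i$. Hence $\E[O_0-O_N]=\E[\sum_{i\le N}\gamma_i]$. By Lemma~\ref{lem:piece}, there is an outcome with an $s$-light piece $A^*$ such that
\[
O_0-O_N\le6\,\gamma(A^*).
\]
Fix this outcome and consider the target $(v_N,t_N)$. The leg $A^*$ fits it and reaches each of its jobs $v_i$ by travel time $t_i$. Let $U$ be the table at the moment when a pair is recorded for this target.

We claim that $\eta=U(y_0)-O_N/C$ is non-negative. If the processing time after $v_N$ is at least $4W$, this follows from~\eqref{eq:inv} and~\eqref{eq:valmono}. Otherwise, the policy stops after $v_N$, and $O_N=0$. The same two inequalities give $U(v_i,t_i,k)\ge O_i(k)/C$ for $k>s$. Since $O_N\le O_{i-1}$, \eqref{eq:O} implies $\E_S[(O_N-O_i(S))\1_{S>s}]\le\gamma_i$. Therefore,
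\[
\pi_{v_i}(t_i)\ge\frac{\gamma_i}2-\eta\,h_s(v_i)-\frac{\gamma_i}C\ge\frac{\gamma_i}4-\eta\,h_s(v_i).
\]
So $A^*$ has profit at least $\gamma(A^*)/4-3\eta/2$. By Lemma~\ref{lem:lagrange}, the recorded number is at least
\[
\frac{O_N}C+\eta+\frac1{2\beta}\Big(\frac{\gamma(A^*)}4-\frac{3\eta}2\Big)\ge\frac{O_N}C+\frac{\gamma(A^*)}{8\beta}=\frac{O_N+6\gamma(A^*)}C\ge\frac{O_0}C .
\]
This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
Run Algorithm~\ref{alg:roc} on $(x_0,\emptyset)$, where the agent is initially. By Lemmas~\ref{lem:inflate} and~\ref{lem:roc}, the policy earns at least $\opt/(32C)-M/(64C)\ge\opt/(64C)$. The recursion has depth $\dep(x_0)=O(\log B)$ and degree $(nB)^{O(1)}$. All entries of $U$ are multiples of $\eps$ in $[0,nM]$, so all numbers have polynomial encoding size. Each application of Theorem~\ref{thm:fs} takes time $n^{O(\log(nB))}$, which gives the claimed running time.
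\end{proof}

\section{Conclusion}
Stochastic Orienteering has a polynomial time constant-factor approximation, even though its adaptivity gap is unbounded. Our analysis gives a ratio of about $2\cdot10^6$, and it would be interesting to bring it closer to the ratio $2+\eps$ known for Orienteering~\cite{CKP12}.

For correlated rewards, our running time is only quasi-polynomial. One reason is the subroutine of Theorem~\ref{thm:fs}. The other is that the policy remembers all of its checkpoints. We do not know whether a constant number of checkpoints suffices in this setting. Another natural question is whether Theorem~\ref{thm:main} extends to asymmetric distances, with only a constant loss over the deterministic problem. Our proof relies on symmetry in Lemma~\ref{lem:pay}, where the agent walks back to an earlier job of the same block.

\end{document}
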